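\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}\newcommand{\GG}{\mathbb{G}}\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\mathbf{K}}\newcommand{\m}{\mathfrak{m}}\newcommand{\one}{\mathbf{1}}
\newcommand{\Fpbar}{\overline{\F}_p}\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\rbar}{\bar r}\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\chibar}{\overline{\chi}}\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\Rt}{\widetilde{R}}\newcommand{\Gt}{\widetilde{G}}
\newcommand{\St}{\mathrm{St}}\newcommand{\ord}{\mathrm{ord}}\newcommand{\no}{\mathrm{no}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
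\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Sym}{Sym}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[The weight part of Serre's conjecture in rank two]{The weight part of
Serre's conjecture for all definite unitary groups of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We prove the weight part of Serre's conjecture for every
irreducible modular mod $p$ representation, on every totally definite unitary
group of rank two and every totally definite quaternion algebra. There is no
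Taylor--Wiles hypothesis, dihedral representations mod $2$ are included, and the
group may be split, unramified, ramified or anisotropic at the places above $p$.
The proof combines a connectedness theorem for patched deformation rings with
the geometry of the Emerton--Gee stack.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and
let $\rbar:G_F\to\GL_2(\Fpbar)$ be an irreducible representation arising from a
definite unitary group of rank two. The weight part of Serre's conjecture, in
the form that grew out of \cite{BDJ}, predicts that the Serre weights in which
$\rbar$ occurs make up a set $W^?(\rbar)$ defined locally at $p$. Building on
\cite{BLGG13}, Gee, Liu and Savitt proved this when every $F_w/\Q_p$ is totally
ramified \cite[Theorem 6.1.2]{GLS12}, and they later removed the restriction on
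$F_w$ \cite{GLS14,GLS15}. These theorems assume that $p>2$, that
$\zeta_p\notin F$, that $\rbar(G_{F(\zeta_p)})$ is adequate, that $F/F^+$ is
unramified at all finite places and split above $p$, that $[F^+:\Q]$ is even,
and that $\rbar$ has split ramification.

The results were carried over to quaternion algebras in \cite{GK,New}, for $p>2$
and under a Taylor--Wiles hypothesis; see also \cite{GS}. For $p=2$, Wang
\cite{Wang} showed that every modular weight is predicted, but not the converse.
When the places above $p$ are unramified and inert, Kozio\l{} and Morra \cite{KM}
treated representations which are semisimple and generic at $p$, again under a
Taylor--Wiles hypothesis. We prove the conjecture with none of these assumptions
(see Theorem \ref{thm:unitary}).

\begin{ithm}\label{thm:A}
Let $p$ be any prime, let $F$ be any imaginary CM field, and let $G/F^+$ be the
unitary group of a totally definite Hermitian plane over $F$. Suppose that
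$\rbar:G_F\to\GL_2(\Fpbar)$ is irreducible and modular for $G$, and let $\sigma$
be a Serre weight for $G$. Then $\rbar$ is modular of weight $\sigma$ if and
only if $\sigma\in W^?(\rbar)$.
\end{ithm}

The terms are defined in Section \ref{sec:defs}. In particular we obtain
Conjecture 2.2.4 of \cite{GLS12} in full. We deduce Theorem \ref{thm:A} from its
analogue for Hilbert modular forms (see Theorem \ref{thm:quat}).

\begin{ithm}\label{thm:B}
Let $p$ be any prime, and let $D$ be a totally definite quaternion algebra over
a totally real field $L$. Suppose that $\rhobar:G_L\to\GL_2(\Fpbar)$ is
irreducible and modular for $D$. Then $\rhobar$ is modular of weight $\sigma$ if
and only if $\sigma\in W^?(\rhobar)$.
\end{ithm}

When $\rhobar$ has small image, Taylor--Wiles primes cannot kill its dual Selmer
group. Skinner and Wiles \cite{SW99,SW01} dealt with this by working at
one-dimensional points of a Hida family, and Allen \cite{All14} extended their
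method to nearly ordinary, residually dihedral $2$-adic representations; see
\cite{Tho} for another approach when $p$ is odd. The work closest to our global
argument is that of Dotto and Thorne \cite{DT}, on ordinary, residually
reducible representations with $p$ odd. They replace the Hida family by a
patched deformation ring, use auxiliary Steinberg places and class field theory
to make the locus of small image have large codimension, and then patch again
and appeal to a connectedness theorem. Section \ref{sec:patching} has the same
outline. We apply it to the dihedral locus, and we work over the normalisation
of an arbitrary component of the local deformation rings, so that ordinarity
plays no role. To include $p=2$ we let the determinant vary, as Khare and
Wintenberger do in \cite{KW}, and we choose Taylor--Wiles primes at which all
$S$-units are highly divisible.

The other half of the proof takes place on the Emerton--Gee stack \cite{EG}. An
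irreducible component of the stack can have both ordinary and non-ordinary
formal branches at the same point. This lets us pass from supercuspidal modular
lifts, which are easy to construct, to ordinary and Steinberg ones, without the
higher rank automorphy lifting theorems used in \cite{BLGG12,BLGG13}. We then
read off the weights from the supports of patched modules. The relation between
weights and components is due to \cite{CEGS} for $p>2$, and the comparison of
special fibres through the stack is also used in \cite{EGPZ}, under
Taylor--Wiles hypotheses.

As in the conjecture itself, the level away from $p$ is not prescribed. Our
argument enlarges it at some auxiliary places, and we do not show that these can
be removed. We do not treat reducible representations or Shimura curves.

Section \ref{sec:defs} contains the definitions, and Section \ref{sec:local} the
local results. In Section \ref{sec:cong} we establish some congruences between
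automorphic forms. Section \ref{sec:patching} carries out the patching argument,
and Section \ref{sec:lifts} constructs modular lifts on prescribed components.
The two theorems are proved in Section \ref{sec:global}.

\subsection{Notation}
We write $\epsilon$ for the $p$-adic cyclotomic character, which has Hodge--Tate
weight $1$, and $\ebar$ for its reduction. We identify Galois and idelic
characters by class field theory, sending uniformisers to geometric Frobenius
elements. At a finite place $v$, we let $\Frob_v$ be an \emph{arithmetic}
Frobenius, $\varpi_v$ a uniformiser, $k_v$ the residue field and $q_v=|k_v|$.
Teichm\"uller lifts are written $[\,\cdot\,]$.

Our coefficient field is a finite extension $E/\Q_p$, with ring of integers
$\cO$, uniformiser $\varpi$ and residue field $\F$. It is always large enough
that the finitely many objects under discussion are defined over it, and that
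components of local deformation rings are geometrically irreducible. We fix an
isomorphism $\Qpbar\cong\mathbb{C}$.

By \emph{Chevalley's theorem} \cite{Che} we mean that every finite index
subgroup of the units of a number field contains a congruence subgroup. Its
proof by the Chebotarev theorem shows that the primes in the modulus can be
taken outside any finite set, and split in any given finite extension.

\section{Serre weight conjectures: definitions}\label{sec:defs}

\subsection{Local definitions}
Let $K/\Q_p$ be finite, with residue field $k$ of order $q$. A \emph{Serre
weight} is an irreducible $\Fpbar$-representation of $\GL_2(k)$. It has the form
\[\sigma_a=\bigotimes_{j:k\to\Fpbar}
 \bigl(\det{}^{a_{j,2}}\otimes\Sym^{a_{j,1}-a_{j,2}}k^2\bigr)\otimes_{k,j}\Fpbar,
 \qquad 0\le a_{j,1}-a_{j,2}\le p-1,\]
and we fix one such $a$ for each weight, with $a=0$ for the trivial weight
$\one$. Put $\omega^{a_i}=\prod_j\omega_j^{a_{j,i}}$, where the $\omega_j$ are
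the fundamental characters of $I_K$. A weight of dimension $q$ is called
\emph{Steinberg}; it equals $\sigma^\flat\otimes\St$ for a character
$\sigma^\flat$. For any other weight we set $\sigma^\flat=\sigma$. Two weights
$\sigma,\sigma'$ have the same ordered pair $(\omega^{a_1},\omega^{a_2})$ exactly
when $\sigma^\flat=\sigma'^\flat$.

A \emph{lift} of $\sigma_a$ is a family $\lambda=(\lambda_\kappa)$, indexed by
the embeddings $\kappa:K\to\Qpbar$, such that above each $j$ one
$\lambda_\kappa$ is $a_j$ and the rest are $(0,0)$. A de Rham representation has
\emph{Hodge type} $\lambda$ if its $\kappa$-labelled Hodge--Tate weights are
$\lambda_{\kappa,1}+1$ and $\lambda_{\kappa,2}$.

Let $\rhobar:G_K\to\GL_2(\Fpbar)$ be continuous. We let $W^?(\rhobar)$ be the set
called $W^{\mathrm{explicit}}(\rhobar)$ in \cite{GLS15,Wang}. If $\rhobar$ is
reducible, then $\sigma\in W^?(\rhobar)$ means that $\rhobar$ has a
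\emph{reducible} crystalline lift whose Hodge type is a lift of $\sigma$. If
$\rhobar$ is irreducible, the set is given by an explicit formula in terms of
$\rhobar|_{I_K}$, which we need only through the following result.

\begin{thm}[{\cite[Theorem 6.1.8]{GLS15}; \cite[Theorem 5.4]{Wang} for $p=2$}]
\label{thm:GLS}
We have $\sigma\in W^?(\rhobar)$ if and only if $\rhobar$ has a crystalline lift
whose Hodge type is a lift of $\sigma$.
\end{thm}

For the quaternion division algebra over $K$, a Serre weight is a character
$\sigma$ of $\F_{q^2}^\times$, which we also view as a character of $I_K$.
Following \cite{GS}, we say that $\sigma$ is predicted for $\rhobar$ in two
cases:
\begin{itemize}
\item $\sigma\ne\sigma^q$, and $\rhobar$ has a potentially crystalline lift of
Hodge type $0$ and inertial type $[\sigma]\oplus[\sigma]^q$;
\item $\sigma=\sigma^q$, and $\rhobar$ is an extension of $\chibar$ by
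$\chibar\ebar$ with $\chibar|_{I_K}=\sigma$.
\end{itemize}

\subsection{Quaternion algebras}
Let $D$ be a totally definite quaternion algebra over a totally real field $L$,
and write $D_f=D\otimes_L\A_{L,f}$. Fix a maximal order, and put
$\bK_v=\cO_{D,v}^\times$ and $\bK_p=\prod_{v|p}\bK_v$. A \emph{level} is an open
subgroup $U=\prod_{v\nmid p}U_v$ of $\prod_{v\nmid p}\bK_v$. It is \emph{neat} if
some $U_v$ has torsion-free image in $D_v^\times/L_v^\times$. A Serre weight for
$D$ is an irreducible smooth $\Fpbar$-representation $\sigma=\otimes\sigma_v$ of
$\bK_p$.

\begin{defn}
A representation $\rhobar:G_L\to\GL_2(\Fpbar)$ is \emph{modular of weight
$\sigma$ and level $U$} if there is a non-zero function
$f:D^\times\backslash D_f^\times/U\to\sigma$, with $f(gu)=u^{-1}f(g)$ for
$u\in\bK_p$, such that the usual Hecke operators satisfy
\[T_vf=\tr\rhobar(\Frob_v)f,\qquad q_vS_vf=\det\rhobar(\Frob_v)f\]
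for all but finitely many $v$. When the weight or level is omitted, it is
arbitrary. We let $W^?(\rhobar)$ be the set of $\sigma$ such that each $\sigma_v$
is predicted for $\rhobar_v:=\rhobar|_{G_{L_v}}$.
\end{defn}

\subsection{Unitary groups}\label{ss:unitary}
Let $G$ be as in Theorem \ref{thm:A}, and put $L=F^+$. There is a totally
definite quaternion algebra $D/L$ such that the similitude group of $G$ is
\[\Gt=(D^\times\times F^\times)/\{(t,t^{-1}):t\in L^\times\},\]
and $G$ is the kernel of $\nu(g,z)=\Nrd(g)\Nm(z)$. If $v=ww^c$ splits in $F$, then
$D_v$ is split and $\iota_w(g,z)=gz_w$ identifies $G(L_v)$ with $\GL_2(F_w)$. Let
$\widetilde\bK_v$ be the image of $\bK_v\times\cO_{F,v}^\times$, and let
$\bK_v^G=\widetilde\bK_v\cap G(L_v)$. This is $\GL_2(\cO_{F_w})$ at a split place,
and it is hyperspecial wherever $G$ is unramified. Every hyperspecial subgroup
arises from some maximal order.

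A Serre weight for $G$ is an irreducible smooth $\Fpbar$-representation of
$\bK_p^G=\prod_{v|p}\bK^G_v$. We define ``$\rbar$ is modular of weight $\sigma$''
as for $D$, using functions on $G(L)\backslash G(\A_{L,f})$ and the operators
$T_w,S_w$ at split places $w$. This agrees with the normalisation of
\cite{GLS12}, where the level is also required to be hyperspecial at inert
places. Theorem \ref{thm:unitary} takes care of that requirement.

A \emph{descent} of an irreducible $\rbar$ is a pair consisting of
$\rhobar:G_L\to\GL_2(\Fpbar)$ and a character $\chi:G_F\to\Fpbar^\times$ such that
\[\rbar\cong\rhobar|_{G_F}\otimes\chi^c,\qquad
 \chi|_{\A_L^\times}=\ebar(\det\rhobar)^{-1}.\]
We will see that a modular $\rbar$ has a descent. It is unique up to the twists
$(\rhobar\otimes\theta,\chi\theta^{-1}|_{G_F})$ by characters $\theta$ of $G_L$.
Indeed $\chi^c/\chi=\ebar^{-1}\det\rbar$, so two choices of $\chi$ differ by a
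character which extends to $G_L$; and $\rhobar|_{G_F}$, being irreducible,
determines $\rhobar$ up to the quadratic character of $F/L$. Hence the set
\[W^?(\rbar)=\{(\sigma_0\otimes\chi^{-1})|_{\bK_p^G}:\sigma_0\in W^?(\rhobar)\}\]
does not depend on the descent. Its factor at $v$ depends only on the local
parameter, that is, on $(\rhobar_v,\chi_v)$ up to twist. At a split place it
corresponds under $\iota_w$ to $W^?(\rbar|_{G_{F_w}})$, so we recover the usual
prediction.

\section{Local deformation rings}\label{sec:local}

\subsection{Components}
Let $K/\Q_l$ be finite, let $\rhobar:G_K\to\GL_2(\F)$ be continuous, and put
$\mu=\epsilon[\ebar^{-1}\det\rhobar]$. Let $R^\square$ be the universal lifting
ring, and $R^{\square,\mu}$ its quotient of determinant $\mu$. Call a lift to
$\Zpbar$ \emph{admissible} if it has determinant $\mu$ and, when $l=p$, is
potentially semistable of Hodge type $0$. A \emph{component of type $\tau$} is a
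reduced irreducible component of the closure in $\Spec R^{\square,\mu}$ of the
admissible lifts of inertial type $\tau$. (Inertial types do not record the
monodromy operator.) We use the following facts.

\begin{itemize}
\item[(L1)] All $\Zpbar$-points of a component of type $\tau$ are admissible of
type $\tau$. Components are stable under conjugation by matrices congruent to
$1$, and have dimension $4$ if $l\ne p$ and $4+[K:\Q_p]$ if $l=p$. A lift with
generic Weil--Deligne representation lies on only one component. See
\cite[\S3.3]{Kis08}, \cite[\S\S1.2--1.3]{BLGGT} and \cite[\S1.2]{All16}.

\item[(L2)] Call a component \emph{special} if some point has non-zero
monodromy. Such points are then dense, and they are extensions of $\chi$ by
$\chi\epsilon$ for a fixed $\chi$ with $\chi^2=\mu\epsilon^{-1}$. So every point
has semisimplification $\chi\oplus\chi\epsilon$, and those with generic
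Weil--Deligne representation have non-zero monodromy.

\item[(L3)] Suppose that $\rhobar$ and $\ebar$ are trivial. There is one special
component with $\chi=1$. If $l\ne p$, the unramified lifts form the only
non-special component of trivial type. If $l=p$, the Barsotti--Tate lifts with
an unramified quotient form one component $C^\ord$, and the other Barsotti--Tate
lifts, if there are any, form one component $C^\no$. See
\cite[\S\S2.5--2.6]{Kis09a} and \cite[Proposition 2.3]{Gee} for $p>2$, and
\cite[\S\S2.3--2.5]{Kis09b} for $p=2$. (The argument for the special component
is the same for all $l$: by Kummer theory, lifts together with a line on which
$G_K$ acts by $\epsilon$ form a formally smooth formal scheme with underlying
space $\mathbb{P}^1$.)

\item[(L4)] If $l=p$ and $C$ is non-special of trivial type, the representation
over any finite quotient of $\cO(C)$ has a finite flat model, which can be taken
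unipotent if $C=C^\no$. Indeed, by compactness it is a subquotient of a finite
sum of lattices given by points of $C$. These are Tate modules of $p$-divisible
groups, with no multiplicative part if $C=C^\no$.
\end{itemize}

Restriction to a large enough finite extension of $K$ carries any component into
one of those in (L3). We call a component \emph{ordinary} if it is carried into
$C^\ord$, and \emph{plain} if it is neither special nor ordinary. Its
\emph{shape} is whichever of these three words applies. A component is plain if
one of its points has irreducible Weil--Deligne representation.

\begin{lem}\label{lem:ordnotno}
If $l=p$ and $\rhobar,\ebar$ are trivial, then the special fibre of $C^\ord$ is
not contained in $C^\no$.
\end{lem}
\begin{proof}
Let $u=1+\pi_K$ with $\pi_K$ a uniformiser, and let $c$ be its Kummer cocycle.
The lift $\left(\begin{smallmatrix}\epsilon&tc\\0&1\end{smallmatrix}\right)$ over
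$\cO[[t]]$ lies on $C^\ord$. Suppose that its reduction mod $\varpi$ lies on
$C^\no$. By (L4) applied modulo $(\varpi,t^2)$, the extension of $\Z/p$ by $\mu_p$
with class $u$ has a unipotent finite flat model $\mathcal{G}$. Let $\mathcal{H}$
be the closure of $\mu_p$. By \cite{TO} it has equation $X^p=aX$, and
$v(a)<v(p)$ because $\mathcal{H}$ is not multiplicative.

The fibre of $\mathcal{G}$ over the section $1$ of $\mathcal{G}/\mathcal{H}$ is
an $\mathcal{H}$-torsor. Its ring of functions is therefore an order in
$K(u^{1/p})$ with the same discriminant as $\mathcal{H}$, of valuation $pv(a)$.
But $(1+X)^p-u$ is Eisenstein, so the discriminant of the maximal order has
valuation $pv(p)>pv(a)$. This is impossible.
\end{proof}

\subsection{Special fibres}
Now take $l=p$, and let $\cX$ be the stack of rank two \'etale
$(\varphi,\Gamma)$-modules for $K$. The following results of \cite{EG} hold for
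all $p$.

\begin{itemize}
\item[(S1)] (Theorem 6.5.1.) The reduced stack $\cX_{\mathrm{red}}$ is algebraic
of finite type over $\F$, and its $\Fpbar$-points are the two-dimensional
representations of $G_K$. Its irreducible components $\cX_\sigma$ have dimension
$[K:\Q_p]$ and are indexed by Serre weights. We normalise the indexing so that a
dense open part of $\cX_{\sigma_a}$ consists of non-split extensions of
$\chibar_2$ by $\ebar\chibar_1$ with $\chibar_i|_{I_K}=\omega^{a_i}$. These are
tr\`es ramifi\'ees if and only if $\sigma_a$ is Steinberg.

\item[(S2)] (\S4.8.) For each Hodge type $\lambda$ and inertial type $\tau$
there is a closed, $\cO$-flat, $p$-adic formal substack $\cX^{\lambda,\tau}$
whose $\Zpbar$-points are the potentially crystalline representations of these
types. Its reduced special fibre is a union of components $\cX_\sigma$. Its
pullback along the versal morphism $\Spf R^\square\to\cX$ is given by the
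potentially crystalline lifting ring $R^{\lambda,\tau}$. We omit $\tau$ when it
is trivial.
\end{itemize}

The next proof adapts those of \cite[Lemma 6.1.6]{BLGG12} and
\cite[Proposition 5.2.9]{GLS12}. A potentially semistable version of the lemma
is in \cite[\S3.1]{EGPZ}.

\begin{lem}\label{lem:cover}
Each $\cX_\sigma$ lies in some $\cX^{0,\tau}$ with $\det\tau$ of order prime to
$p$.
\end{lem}
\begin{proof}
Fix a character $\zeta$ of $G_K$ of $p$-power order with $\zeta^2$ ramified. It
suffices to lift each extension in (S1) to an extension of
$\chi_2=[\chibar_2]\zeta^{-1}$ by $\epsilon\chi_1$, where $\chi_1$ is
$[\chibar_1]\zeta$ times a residually trivial unramified character. Indeed
$\theta=\chi_1/\chi_2$ is non-trivial, so such an extension is potentially
crystalline of Hodge type $0$, and its inertial type depends only on $\sigma$.

If $\overline\theta\ne1$, then $H^2(G_K,\cO(\epsilon\theta))=0$ and every class
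lifts. Otherwise write $\theta=1+\varpi^n\alpha$ with $n$ maximal. By local
duality, a class $c\in H^1(G_K,\F(\ebar))$ lifts if and only if
$c\cup\overline\alpha=0$. Let $u\in H^1(G_K,\F)$ be non-zero and unramified, fix
a Frobenius lift $\phi$, and let $n_0$ be maximal with
$\theta|_{I_K}\equiv1\bmod\varpi^{n_0}$. Enlarging $E$, assume that $n_0\ge2$. If
$c\cup u=0$, take $\theta(\phi)=1+\varpi$, so that $\overline\alpha\in\F u$. If
$c\cup u\ne0$, take $\theta(\phi)=1+\varpi^{n_0}x$. As $x$ varies,
$\overline\alpha$ runs through a coset of $\F u$, so one choice gives
$c\cup\overline\alpha=0$.
\end{proof}

For $p>2$ the following is contained in \cite{CEGS}.

\begin{prop}\label{prop:crysfibre}
If $\lambda$ is a lift of $\sigma$ and $\cX_{\sigma'}\subset\cX^\lambda$, then
$\sigma'\in\{\sigma,\sigma^\flat\}$. In particular, the reduced special fibre of
$\cX^0$ is $\cX_\one$.
\end{prop}
\begin{proof}
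By flatness and Theorem \ref{thm:GLS}, every reducible point of $\cX_{\sigma'}$
lifts to a crystalline extension of some $\psi_2$ by some $\psi_1$, of Hodge type
a lift $\lambda'$ of $\sigma$. Up to unramified twists there are finitely many
pairs $(\psi_1,\psi_2)$. Fix one, and let $h$ be the number of embeddings at which
$\psi_1$ has the larger Hodge--Tate weight. We claim that the reductions obtained
from all unramified twists of this pair lie in a closed substack of dimension at
most $h$.

These twists form two rank one $(\varphi,\Gamma)$-modules over
$\cO\langle a^{\pm1},b^{\pm1}\rangle$. By \cite[\S5.1]{EG}, their extensions are
computed, compatibly with base change, by a complex $P^0\to P^1\to P^2$ of finite
projective modules. Let $r$ be the rank of $P^0$, and let $Y$ be the $p$-adic
formal scheme of cocycles in $P^1$. The universal extension gives a morphism
$Y\to\cX$. It is invariant under the smooth group $P^0\rtimes\mathbf{G}_m^2$,
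which acts by changing the splitting and rescaling the two characters.

Let $Y'$ be the $\cO$-flat part of the preimage of $\cX^{\lambda'}$. It is stable
under this group. At each characteristic zero point $(a,b)$ the Bloch--Kato group
$H^1_f$ has dimension $h$. So the generic fibre of $Y'$, and hence also $Y'_\F$,
has dimension at most $2+r+h$. The group acts freely on the fibres
$Y'_\F\times_\cX\Spec\Fpbar$, so these have dimension at least $r+2$ at every
point. This proves the claim.

Consequently some point in the dense open part of $\cX_{\sigma'}$ described in
(S1) has a lift with $h=[K:\Q_p]$. Writing $\sigma=\sigma_a$, we then have
$\overline\psi_1|_{I_K}=\ebar\omega^{a_1}$ and
$\overline\psi_2|_{I_K}=\omega^{a_2}$. As the point is non-split, this gives
$\sigma'^\flat=\sigma^\flat$. Finally, if $\sigma$ is a character, the lift is a
twist of an ordinary Barsotti--Tate representation. Its reduction is then not
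tr\`es ramifi\'ee, so $\sigma'$ is not Steinberg.
\end{proof}

Let $X_\sigma\subset\Spec R^\square$ be the pullback of $\cX_\sigma$, and let
$X_\sigma^\mu=X_\sigma\cap\Spec R^{\square,\mu}$. A \emph{branch with label
$\sigma$} is a generic point of $X^\mu_\sigma$. One exists if and only if
$\rhobar$ lies on $\cX_\sigma$.

\begin{lem}\label{lem:branch}
Let $y$ be a branch with label $\sigma$.
\begin{enumerate}
\item The closure of $y$ has dimension $3+[K:\Q_p]$, and
$y\in\Spec R^{\lambda,\tau}$ if and only if
$\cX_\sigma\subset\cX^{\lambda,\tau}$.
\item If $\cX_\sigma\subset\cX^{0,\tau}$ and $\det\tau$ has order prime to $p$,
then $y$ lies on a non-special component of type $\tau$.
\end{enumerate}
Conversely, each generic point of the special fibre of a non-special component
is a branch.
\end{lem}
\begin{proof}
By versality the non-empty $X_\sigma$ are equidimensional of dimension
$4+[K:\Q_p]$, and their pairwise intersections have smaller dimension. Suppose
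that $\det\tau$ has order prime to $p$, and let $R^{0,\tau,\mu}$ be the quotient of
$R^{0,\tau}$ of determinant $\mu$. Twisting by the universal unramified character
gives a map
\[\Spec R^{0,\tau,\mu}[[t]]\to\Spec R^{0,\tau}.\]
It is a pullback of squaring on the formal multiplicative group, so it is finite,
flat and surjective. Thus $R^{0,\tau,\mu}$ is $\cO$-flat, and its spectrum is the
union of the non-special components of type $\tau$.

Twisting preserves each irreducible component of the special fibre of
$\Spec R^{0,\tau}$. By Lemma \ref{lem:cover} it therefore preserves every
$X_\sigma$. It follows that the $X_\sigma^\mu$ are equidimensional of dimension
$3+[K:\Q_p]$, with pairwise intersections of smaller dimension. All the
assertions now follow from (S2).
\end{proof}

\section{Congruences}\label{sec:cong}

\subsection{Automorphic forms}
Until the end of Section \ref{sec:lifts}, $\rhobar:G_L\to\GL_2(\F)$ is absolutely
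irreducible and modular, and $L(\rhobar)$ is the field that it cuts out. Put
$\psi=[\ebar(\det\rhobar)^{-1}]$, a totally even character, and
$\mu=\epsilon\psi^{-1}$. Levels are assumed to be neat, with $\psi$ trivial on
their central elements.

An \emph{automorphic lift} is a cuspidal representation $\pi$ of $\GL_2(\A_L)$, of
parallel weight two and central character $\psi$, whose Galois representation
$\rho_\pi$ lifts $\rhobar$. By local-global compatibility (see \cite{Kis08} at
$p$), $\rho_\pi$ is admissible at each finite $v$, and its Weil--Deligne
representation corresponds to the generic representation
$\pi_v^\vee\otimes|\det|^{1/2}$.

Let $V$ be a finitely generated $\cO$-module with a continuous action of $\bK_p$
of central character $\psi^{-1}$. We write $S(U,V)$ for the space of $V$-valued
forms on $D$ of level $U$ and central character $\psi$, localised at the maximal
ideal of the Hecke algebra given by $\rhobar$. As $U$ is neat, this is exact in
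$V$. The Hecke algebra of $S(U,V)$ carries a deformation of $\rhobar$ of
determinant $\mu$, in which $\Frob_v$ has trace $T_v$. Call $V$ a \emph{smooth
lattice} if it is $\cO$-free and the action has open kernel. In that case
$S(U,V)[1/p]$ is described, through the Jacquet--Langlands correspondence, by
finitely many automorphic lifts; we say that these \emph{contribute} to it.

By strong approximation, a mod $p$ form invariant under some $\SL_2(L_v)$ factors
through $\Nrd$, and so is Eisenstein. Thus no non-zero mod $p$ form in our
localised spaces has this invariance. We refer to this as Ihara's lemma.

\begin{lem}\label{lem:entail}
Let $v|p$ be a place at which $D$ splits and $\sigma_v$ is Steinberg. If
$\rhobar$ is modular of weight $\sigma_v^\flat\otimes\sigma^v$ and level $U$, then
it is modular of weight $\sigma_v\otimes\sigma^v$ and level $U$.
\end{lem}
\begin{proof}
The induction of $\sigma_v^\flat$ from the Iwahori subgroup to $\bK_v$ is
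$\sigma_v^\flat\oplus\sigma_v$. So if $S(U,\sigma_v\otimes\sigma^v)=0$, every form
transforming by $\sigma_v^\flat$ under the Iwahori subgroup does so under $\bK_v$.
Apply this to the translate of a non-zero
$f\in S(U,\sigma_v^\flat\otimes\sigma^v)$ by $\mathrm{diag}(1,\varpi_v)$. We find
that $f$ is invariant under $\SL_2(L_v)$, contrary to Ihara's lemma.
\end{proof}

The following is the level raising argument of \cite{Tay}; compare
\cite[\S3.1]{Kis09a}.

\begin{lem}\label{lem:raise}
Suppose that $\rhobar$ is modular for $D$ of level $U$, and let $L_1/L$ be finite.
There are a set $\Sigma$ of five or six places, split completely in
$L_1L(\rhobar)(\zeta_p)$ and prime to $p$, and an automorphic lift $\pi$, such
that $\pi_v$ is supercuspidal for $v|p$, is a twist of the Steinberg
representation for $v\in\Sigma$, and at every other finite $v$ transfers to a
representation of $D_v^\times$ with $U_v$-invariants.
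\end{lem}
\begin{proof}
For any definite quaternion algebra, let $J=\prod_{v|p}J_v$ be a Sylow pro-$p$
subgroup of $\bK_p$. Define a character $\theta$ of $J$ to be trivial at the
ramified places, and at the split places by
\[\begin{pmatrix}a&b\\\varpi_vc&d\end{pmatrix}\mapsto e_v(b+c),\]
where $e_v$ is a non-trivial character of $k_v$. Let $V$ be the induction of
$\theta\psi^{-1}$ from $J\cO_{L,p}^\times$ to $\bK_p$. Since $\theta$ is residually
trivial, every Serre weight of central character $\overline\psi^{-1}$ occurs in
$V/\varpi$. A lift contributing to $S(U,V)$ is in the discrete series at all
$v|p$. At the split places it contains a ramified simple stratum, so it is
supercuspidal \cite[\S14.5]{BH}.

Choose $v_1,\dots,v_6$ split as in the statement, at which $D$ is split and $U$
is maximal. Let $D_0=D$. For $i\ge1$ let $D_i$ be the definite algebra ramified
at $v_1,\dots,v_i$, at the places prime to $p$ where $D$ ramifies, and at one
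place above $p$ if parity requires it. Give it the level which is maximal at
$v_1,\dots,v_i$ and agrees with $U$ elsewhere, and call this level $U$ again. We
show by induction that $\rhobar$ is modular for $D_i$ of level $U$.

Work on $D_i$, and put $v=v_{i+1}$. The degeneracy map
$d:S(U,V)^2\to S(U_0(v),V)$ is injective mod $\varpi$ by Ihara's lemma. The same
holds for the dual coefficients, so the adjoint map $d^*$ is surjective. If no
lift new at $v$ contributed, $d$ would be an isomorphism, and $d^*d$ would be
surjective. But $S(U,V)\ne0$, and up to a unit $d^*d$ has determinant
$T_v^2-(q_v+1)^2\psi(\varpi_v)$, which lies in the maximal ideal. So there is a
lift new at $v$, and it transfers to $D_{i+1}$.

One of $D_5,D_6$ is split above $p$. Take $\pi$ contributing to $S(U,V)$ on that
algebra.
\end{proof}

\subsection{Crystalline lifts}
We need weight elimination for whole Hecke algebras. A lift $\lambda$ need not
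satisfy the parity condition for algebraic Hilbert modular forms, so we use the
familiar device of base change to a CM field, due to Blasius and Rogawski.

\begin{prop}\label{prop:crys}
Let $\sigma$ be a Serre weight with $S(U,\sigma)\ne0$, with Hecke algebra $\TT$.
Let $v|p$ be a place at which $D$ splits, and let $\lambda_v$ be a lift of
$\sigma_v$. Then the restriction to $G_{L_v}$ of the deformation over $\TT$ is a
$\TT$-point of $R^{\lambda_v}$.
\end{prop}
\begin{proof}
We are free to shrink $U$. Choose lifts at all the split places above $p$, and
put $\lambda_\kappa=0$ at the others. Let $W_\lambda$ be the algebraic
representation of highest weight $\lambda$, with its standard lattice, and let
$V_0$ be the Teichm\"uller lift of the part of $\sigma$ at the ramified places.
Put $n_\kappa=\lambda_{\kappa,1}+\lambda_{\kappa,2}$ and
$z^n=\prod_\kappa\kappa(z)^{n_\kappa}$. For totally positive $a\in L$, let $s(a)$
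be the positive square root of $a^n$.

Choose a continuous, residually trivial character $\xi$ of $\cO_{L,p}^\times$ with
$\xi(z)^2=z^n$ near $1$. Then $s/\xi$ has finite order on totally positive units.
By Chevalley's theorem there is a continuous character $\Xi$ of $\A_{L,f}^\times$
which is $s$ on totally positive elements, is $\xi$ on $\cO_{L,p}^\times$, and is
smooth away from $p$. The lattice
$V=W_\lambda\otimes V_0\otimes(\xi^{-1}\circ\Nrd)$ lifts $\sigma$, and its central
character has finite order. By Chevalley's theorem again, the inverse of this
central character extends to a finite order character $\psi'$ of
$\A_{L,f}^\times/L^\times$ congruent to $\psi$. Let $S'$ be the analogue of $S(U,V)$
with central character $\psi'$. After shrinking $U$ we have
$S'/\varpi=S(U,\sigma)$.

For $f\in S'$ put $\tilde f(g)=\Xi(\Nrd g)^{-1}g_pf(g)$, where $g_p$ acts on
$W_\lambda$. This function is smooth, is invariant under $\bK_v$ at the split
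$v|p$, and satisfies
$\tilde f(\gamma g)=s(\Nrd\gamma)^{-1}\gamma\tilde f(g)$ for $\gamma\in D^\times$.
So it is a classical automorphic form. Hence the Hecke algebra $\TT'$ of $S'$ is
reduced, and an eigenform $f$ gives a cuspidal representation $\pi$ of
$\GL_2(\A_L)$, unramified at $v$, of weights
$\lambda_{\kappa,1}-\lambda_{\kappa,2}+2$ and with central character
$\prod_\kappa\mathrm{sgn}^{n_\kappa}$ at infinity. Let $\rho_f$ be the
corresponding specialisation of the deformation over $\TT'$.

Choose a CM quadratic extension $F_1/L$, split above $p$, over which $\rhobar$
stays absolutely irreducible. Choose one place of $F_1$ over each place above
$p$. This extends each $\kappa$ to $F_1$, and so defines $z^n$ on $F_1$. Let
$\chi$ be a Hecke character of $F_1$, unramified above $p$, of infinity type
$\prod_\kappa(\kappa z/|\kappa z|)^{-n_\kappa}$. Then $\pi_{F_1}\otimes\chi$ is
cuspidal, polarisable and regular algebraic, of weight $\lambda_\kappa$ at
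$\kappa$. By \cite[Theorem 2.1.1]{BLGGT} its Galois representation $r$, in our
normalisation, is crystalline of Hodge type $\lambda_v$ at the chosen place over
$v$. The character
\[\theta(z)=\chi(z)\,\Xi(\Nm z)^{-1}(z_p^c)^n\]
of $\A_{F_1,f}^\times$ is trivial on $F_1^\times$, and comparing Frobenius
eigenvalues gives $r\cong\rho_f|_{G_{F_1}}\otimes\theta^{-1}$. On the units at
the chosen place, $\theta^{-1}$ is $\xi_v$.

Extend $\xi_v$ to a residually trivial character of $G_{L_v}$. We have shown that
$\rho_f|_{G_{L_v}}\otimes\xi_v$ is a point of $R^{\lambda_v}$ for every $f$. As
$\TT'$ is reduced and $\cO$-flat, the same holds over $\TT'$. Now reduce
modulo~$\varpi$.
\end{proof}

\section{Patching}\label{sec:patching}

A \emph{component of $\rhobar$} is a family $C=(C_v)$ of components for the
$\rhobar_v$, with $C_v$ the space of unramified lifts for almost all finite $v$.
Each automorphic lift lies on exactly one component, and we call such components
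\emph{modular}. Let $R_C$ be the universal ring for deformations of determinant
$\mu$ lying on $C$. Throughout this section we assume:
\begin{itemize}
\item[$(*)$] there are five places $v_1,\dots,v_5\nmid p$ at which $\rhobar_v$ is
trivial and $C_v$ is special.
\end{itemize}

\subsection{The patched rings and modules}\label{ss:patch}
Let $S$ be a finite set containing the places above $p\infty$ and those where
$C$ is ramified. When automorphic forms are used, it should also contain the
places where $D$ ramifies or $U$ is not maximal. Enlarge $S$ so that the
$S$-class group is trivial. At a real place the ring $R_v^{\square,\mu}$ is a
domain of dimension $3$ \cite[Proposition 3.3]{KW}, and we let $C_v$ be its
spectrum. Put
\[A=\widehat\bigotimes_{v\in S}R_v^{\square,\mu},\qquad
 A_C=\widehat\bigotimes_{v\in S}\cO(C_v).\]
Then $A_C$ is a domain of dimension $1+3|S|$, by (L1) and
\cite[Lemma 3.3]{BLGHT}.

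Let $\Omega_N=L(\zeta_{p^N},(\cO_{L,S}^\times)^{1/p^N})$ and
$\Omega=\bigcup_N\Omega_N$. Call $g\in G_L$ \emph{regular} if $\rhobar(g)$ has
distinct eigenvalues. The group $G_\Omega$ contains a regular element. To see
this, suppose that the projective image of $G_{L(\zeta_p)}$ were a $p$-group.
Being normal in an irreducible group, it would be trivial, and then the
projective image of $G_L$ would be cyclic, which is absurd. So it contains a
non-trivial element of order prime to $p$. This element comes from $G_\Omega$,
because $\Omega/L(\zeta_p)$ is pro-$p$.

A \emph{Taylor--Wiles system} $Q$ is a finite set of sequences
$(\mathfrak{q}_N)_{N\ge1}$ of places outside $S$, distinct for each $N$, such
that $\mathfrak{q}_N$ splits completely in $\Omega_N$ and has regular Frobenius.
We write $Q_N$ for the set of $N$th terms, and we choose an eigenvalue of
$\rhobar(\Frob_\mathfrak{q})$ for each $\mathfrak{q}\in Q_N$. Every lift of
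$\rhobar_\mathfrak{q}$ is a sum of two tame characters. Put
\[d_Q=4|S|+|Q|.\]

Let $\Rt_{Q_N}$ be the $A$-algebra classifying $S$-framed deformations of
$\rhobar$ which are unramified outside $S\cup Q_N$ and have determinant $\mu$
\emph{locally at each $v\in S$}. Let $R_{Q_N}$ be the quotient on which the
determinant is $\mu$ globally. We patch with ultraproducts, as in
\cite{Sch,MS}. Fix a non-principal ultrafilter on the positive integers; ``most
$N$'' will mean all $N$ in a member of it. The rings above have a bounded number
of generators. So there are complete Noetherian local $A$-algebras $R_Q$ and
$\Rt_Q$ such that, for each $a$, we have $R_Q/\m^a=R_{Q_N}/\m^a$ and
$\Rt_Q/\m^a=\Rt_{Q_N}/\m^a$ for most $N$. If $\GG$ is the ultrapower of $G_L$,
the universal deformations give a homomorphism $\GG\to\GL_2(R_Q)$. We write
$\rho_x$ for its specialisation at a prime $x$.

The maximal abelian $p$-extension of $L$ which is split at $S$ and unramified
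outside $Q_N$ has as Galois group the $p$-part of
$(\prod_{\mathfrak{q}\in Q_N}k_\mathfrak{q}^\times)/\cO_{L,S}^\times$. By the
definition of $\Omega_N$, this is a quotient of $\Z_p^Q$ which surjects onto
$(\Z/p^N)^Q$. In the limit its characters form a formal torus $T$ of dimension
$|Q|$, and $\mu^{-1}\det$ is a map $\Spf\Rt_Q\to T$. This gives the first of the
following properties; the others come from the inertia groups at $Q_N$ and the
framing variables.

\begin{itemize}
\item[(P1)] $R_Q$ is the quotient of $\Rt_Q$ by $|Q|$ elements. Twisting gives a
map $\Spf R_Q\times T\to\Spf\Rt_Q$ over $A$. It is the pullback of squaring on
$T$, and so is a torsor under the finite flat group $T[2]$.
\item[(P2)] If $Q\subset Q'$, then $R_Q$ is the quotient of $R_{Q'}$ by
$|Q'\setminus Q|$ elements, and $\Rt_Q$ is the quotient of $\Rt_{Q'}$ by
$2|Q'\setminus Q|$ elements.
\item[(P3)] $R_Q$ is an algebra over a power series ring $\Lambda_Q$ over $\cO$
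of dimension $d_Q$, with augmentation ideal $\mathfrak{a}$. Writing
$R_{Q,C}=R_Q\otimes_AA_C$, we have $R_{Q,C}/\mathfrak{a}=R_C$.
\end{itemize}

On the automorphic side, take at $\mathfrak{q}\in Q_N$ the subgroup of the
Iwahori on which the ratio of the diagonal entries has trivial image in the
$p$-part of $k_\mathfrak{q}^\times$. Localise at the chosen eigenvalue of
$U_\mathfrak{q}$, add the framing variables, and patch. This gives an exact
functor $V\mapsto M_Q(V)$ to finite $R_Q$-modules, with
$M_Q(V)/\mathfrak{a}=S(U,V)$, and with $M_Q(V)$ finite free over $\Lambda_Q$ for
each smooth lattice $V$; see \cite[\S7]{KW} and \cite{MS}. These standard facts
use only that $U$ is neat, that $\rhobar$ is absolutely irreducible, and that the
Frobenius elements are regular. No Selmer group is involved.

If $p=2$, then $T[2](\cO)=\{\pm1\}^Q$ consists of quadratic characters $\eta$
split at $S$. Multiplication by $\eta\circ\Nrd$ preserves the localised spaces
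of forms at level $Q_N$, so $\Supp M_Q(V)$ is stable under twisting by
$T[2](\cO)$. If $p>2$, this group is trivial.

\begin{lem}\label{lem:supp}
Let $V$ be a smooth lattice, and let $X$ be an irreducible component of
$\Supp M_Q(V)$. Then $\dim X=d_Q$, and $X$ contains the point defined by some
$\pi$ contributing to $S(U,V)$. For any such $\pi$ and any finite $v\in S$, the
image of $X$ in $\Spec R_v^{\square,\mu}$ lies in the component through
$\rho_\pi|_{G_{L_v}}$.
\end{lem}
\begin{proof}
By freeness, $X$ is finite and surjective over $\Spec\Lambda_Q$, and a point over
$\mathfrak{a}$ gives $\pi$. By local-global compatibility at the levels $Q_N$, the
image of $X$ lies in a finite union of local components, and so in one of them.
By (L1), only one component passes through $\rho_\pi|_{G_{L_v}}$.
\end{proof}

\subsection{Points with small image}
Call $x\in\Spec R_Q$ \emph{large} if $\rho_x(\GG)$ has Zariski dense image in
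$\PGL_2$, and \emph{small} otherwise. Since $\rho_x$ is absolutely irreducible,
at a small point either the projective image is finite, or $\rho_x$ is abelian
on a subgroup of index two. In the second case $\rhobar$ is reducible on that
subgroup, so the subgroup contains $\ker\rhobar$. It is thus the ultrapower
$\GG_H$ of $G_H$ for a quadratic extension $H\subset L(\rhobar)$, and we call $x$
\emph{$H$-dihedral}.

At a point of characteristic $p$ with finite projective image, the traces are
algebraic over $\F$. They are then constant, so $\rho_x\cong\rhobar$. As $R_Q$ is
topologically generated by traces and $4|S|-1$ framing variables, these points
form a closed set of dimension at most $4|S|-1$. We also see that $x$ is small if
and only if all $m$th powers in $\rho_x(\GG)$ commute, where
$m=60|\rhobar(G_L)|$. So the small locus is closed.

The next result is the dihedral counterpart of the bound on the reducible locus
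in \cite{DT}.

\begin{prop}\label{prop:small}
There is a Taylor--Wiles system $Q_1$ such that, for every $Q\supset Q_1$, the
small locus of $\Spec R_{Q,C}$ has dimension at most $d_Q-5$.
\end{prop}
\begin{proof}
Let $H$ be a quadratic field from which $\rhobar$ is induced. We will find a
system $Q_H$ with five elements such that every $H$-dihedral point of
$\Spec R_{Q_H,C}/\varpi$ has finite projective image. By (P2), for $Q\supset Q_H$
the $H$-dihedral locus then has dimension at most
\[(4|S|-1)+1+(|Q|-5)=d_Q-5.\]
The closure of a point with finite projective image has dimension at most
$4|S|$. So we can take $Q_1$ to contain all the $Q_H$, chosen disjoint, and to
have at least five elements.

Let $R$ be the quotient domain at an $H$-dihedral point of characteristic $p$,
for any system $Q$. The restriction of $\rhobar$ to $G_H$ is a sum of two
distinct characters, so the same is true of the restriction of $\rho_x$ to
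$\GG_H$, over $R$. Let $\phi:\GG_H\to1+\m_R$ be the pro-$p$ part of their ratio.
It satisfies $\phi^c=\phi^{-1}$, where $c$ generates $\mathrm{Gal}(H/L)$. We want
to force $\phi=1$. Note that $1+\m_R$ is a torsion-free $\Z_p$-module.

Above a special place, $\phi$ is trivial on the decomposition group by (L2).
Above any other place of $S$ it has finite order on inertia, and so is
unramified. Away from $p$ this is local class field theory. Above $p$, by (L4)
the reductions of $\rho_x$ modulo the $\m_R^a$ become finite flat over a fixed
extension. They are killed by $p$, so by \cite[Th\'eor\`eme A]{Fon} they are all
trivial on a fixed upper ramification group. Hence $\phi$ has finite conductor
over that extension.

Modulo $\m_R^a$ and for most $N$, the character $\phi$ is an idele class character
of $H$, unramified outside $Q_N$. If we can make it unramified at $Q_N$ too, it
is killed by the class number of $H$, and so $\phi=1$.

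Suppose first that $G_\Omega$ has a regular element outside $G_H$. Take for $Q_H$
five sequences of places inert in $H$. At these places the deformation is
abelian, so the two characters agree locally, and $\phi$ is unramified.

Otherwise fix a regular $g_0\in G_{\Omega H}$. Each $v_j$ splits in $H$ as
$w_jw_j^c$. Let $\alpha_j$ generate a positive power of $w_j$, and put
$\beta_j=\alpha_j/\alpha_j^c$. The $\beta_j$ are multiplicatively independent
modulo $L^\times$. By Kummer theory \cite{Rib}, their Kummer characters
$\kappa_j$ define a map $G_{\Omega H}\to\Z_p(1)^5$ with open image. Identify
$\Z_p(1)$ with $\Z_p$. We can then choose $g_1,\dots,g_5\in G_{\Omega H}$ with
$\rhobar(g_i)=\rhobar(g_0)$ and $\det(\kappa_j(g_i))\ne0$. Let $Q_H$ consist of
places whose Frobenius in $\Omega_NL(\rhobar)(\beta_1^{1/p^N},\dots,\beta_5^{1/p^N})$
is $g_i$, and let $\mathfrak{Q}_{i,N}$ be the corresponding places of $H$.

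The power residue symbol at $\mathfrak{Q}_{i,N}$ identifies the local units
modulo $p^N$th powers with $\Z/p^N$, and sends $\beta_j$ to $\kappa_j(g_i)$. Let
$t_i\in1+\m_R$ be the limit of the values of $\phi$ on the generator $1$. Apply
the reciprocity law to $\alpha_j$. Only the $\mathfrak{Q}_{i,N}$ and their
conjugates contribute, because $\phi$ is trivial at $w_j$. As $\phi^c=\phi^{-1}$,
we obtain
\[\prod_{i=1}^5t_i^{\kappa_j(g_i)}=1\qquad(1\le j\le5).\]
The matrix of exponents is non-singular, so every $t_i$ is $1$, as required.
\end{proof}

\subsection{Galois cohomology at large points}
Let $x\in\Spec R_Q$ have dimension one. The normalisation $B$ of $R_Q/x$ is a
complete discrete valuation ring with finite residue field. Let $t$ be a
uniformiser, put $B_n=B/t^n$, and write $\ell$ and $h^i$ for lengths over $B$. Let
$\ad_n$ be the adjoint representation on $M_2(B_n)$, let $\ad_n^0$ be its trace
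zero part, and let $W_n=(\ad_n/B_n)(1)$ be the Tate dual of $\ad^0_n$. For fixed
$n$ and most $N$, these are modules for $G_N:=G_{L,S\cup Q_N}$. We use the same
notation at the closed point, with $n=1$ and $B_1=\F$.

In every characteristic, $\mathfrak{pgl}_2$ has no invariants under $\PGL_2$. So
at a large point $h^0(\GG,W_n)$ is bounded independently of $n$. We use
Poitou--Tate duality and the Greenberg--Wiles formula as in
\cite[8.6.7, 8.7.9]{NSW}; recall that $S$ contains the real places.

\begin{lem}\label{lem:relations}
Write $R_Q=P/I$ with $P=A[[y_1,\dots,y_m]]$, and put $r=m-|S|-|Q|+1$. Then $I$ is
generated by $r+3$ elements. If $x$ is a large point of dimension one, then $I_x$
is generated by $r$ elements.
\end{lem}
\begin{proof}
Both statements follow from the inequality
\[\ell\Hom_P(I,B_n)\le rn+h^0(\GG,W_n),\]
which we prove by the usual obstruction calculation. Fix $n$. By the Artin--Rees
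lemma, for large $a$ each $u\in\Hom_P(I,B_n)$ defines by pushout a square-zero
extension of $A$-algebras $R_u\to R_Q/\m^a$ with kernel $B_n$. For most $N$ the
target is $R_{Q_N}/\m^a$, and we try to lift its framed deformation to $R_u$.

The obstruction to lifting the representation lies in $H^2(G_N,\ad^0_n)$. It is
trivial at $S$, since $R_u$ is an $A$-algebra. It is trivial at $Q_N$ once $p^N$
kills $1+\m_{R_u}$, since tame characters then lift. So it lies in the group
$\mathcal{K}$ of locally trivial classes. If it vanishes, the obstruction to
matching the lift and its frames with the $A$-algebra structure lies in the
cokernel of
\[\delta:Z^1(G_N,\ad_n^0)\oplus\bigoplus_{v\in S}\ad_n\to
 \bigoplus_{v\in S}Z^1(G_{L_v},\ad_n^0),\qquad
 (c,(a_v))\mapsto(c|_{G_{L_v}}-\partial a_v).\]
Both obstructions are additive in $u$. If both vanish we get an $A$-algebra map
$R_Q\to R_u$, and so $u$ is the restriction of an $A$-derivation $P\to B_n$. Such
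restrictions form a module of length $mn-\ell\Der_A(R_Q,B_n)$, and
$\ell\Der_A(R_Q,B_n)=\ell(\ker\delta)-4n$. Since $\ell Z^1=h^1-h^0+3n$, we find
\[\ell\Hom_P(I,B_n)\le(m-|S|+1)n+\sum_{v\in S}(h^1_v-h^0_v)-(h^1-h^0)+\ell\mathcal{K},\]
where $h^i$ and $h^i_v$ refer to the global and local cohomology of $\ad^0_n$.
Duality and the Greenberg--Wiles formula give
\[h^1-h^0-\ell\mathcal{K}=\sum_{v\in S\cup Q_N}(h_v^1-h_v^0)-h^0(G_N,W_n).\]
At $v\in Q_N$ we have $h^1_v-h^0_v=h^0(G_{L_v},W_n)=n$. The inequality follows.
\end{proof}

Put $g_Q=2|Q|+|S|-1$. Let $Z_Q\subset\Spec\Rt_Q$ be the closed set where the
fibre of the module of continuous differentials of $\Rt_Q$ over $A$ has dimension
greater than $g_Q$. By (P2), if $Q\subset Q'$ then
$Z_{Q'}\cap\Spec\Rt_Q\subset Z_Q$.

\begin{lem}\label{lem:tangent}
If $x\in\Spec R_Q$ is a large point of dimension one, then $x\notin Z_{Q'}$ for
some $Q'\supset Q$.
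\end{lem}
\begin{proof}
For $Q'\supset Q$, let $\mathcal{S}_n\subset H^1(G_{L,S},\ad_n(1))$ be the group
of classes trivial at $Q'_N$. For fixed $n$ and most $N$, the Greenberg--Wiles
formula gives
\[\ell\Der_A(\Rt_{Q'},B_n)=2|Q'|n+\ell\mathcal{S}_n-h^0(G_L,\ad_n(1)).\]
(If $\ad_n$ is ramified at $Q_N$, read $G_{L,S\cup Q_N}$ for $G_{L,S}$ here.) At
each place of $Q'_N$ the scalars $B_n(1)$ are a direct summand of $\ad_n(1)$. So a
class in $\mathcal{S}_n$ which dies in $H^1(G_L,W_n)$ comes from a scalar class
which is trivial at $Q_N'$, and hence from
$H^1(G_{L,S},B_n(1))=\cO_{L,S}^\times\otimes B_n$. This group has length
$(|S|-1)n+h^0(G_L,B_n(1))$. Therefore
\[\ell\Der_A(\Rt_{Q'},B_n)\le g_{Q'}n+
 \ell\bigl(\text{image of }\mathcal{S}_n\text{ in }H^1(G_L,W_n)\bigr),\]
and it suffices to choose $Q'$ so that the last term is bounded in $n$.

Let $\Gamma\subset\GG$ be the ultrapower of $G_{\Omega L(\rhobar)}$. It is normal
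with virtually solvable quotient. As $x$ is large, $\rho_x|_\Gamma$ is absolutely
irreducible. Fix a regular $g_0\in G_\Omega$. Let $\cZ$ be the module of cocycles
$\GG\to\varinjlim_n\ad_n(1)$ which come, for some $n$, from a sequence of
continuous cocycles $G_N\to\ad_n(1)$. The module $\cZ[t]$ is finite, so $\cZ$ is
Artinian. For $g\in g_0\Gamma$ put $e_g(c)=\tr(c(g)\rho_x(g))$. The common kernel
$\cZ^0$ of the $e_g$ is then cut out by finitely many of them, say
$e_{g_1},\dots,e_{g_s}$.

We claim that $\cZ^0$ has finite image in $H^1(\GG,\varinjlim W_n)$. Its divisible
part has finite index. So it is enough to show that a cocycle $c$ of $\GG$ in
$M_2(B[1/t])(1)$, killed by all the $e_g$, is the sum of a coboundary and a
scalar cocycle. The cyclotomic character is trivial on $g_0$ and $\Gamma$, so
$\rho'=(1+\varepsilon c)\rho_x$ is a representation of the group they generate,
over the dual numbers. Suppose that $a\in B[1/t][\Gamma]$ has $\rho_x(a)=0$, and
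write $\rho'(a)=\varepsilon Y$. The hypothesis gives $\tr(\rho_x(g_0\gamma)Y)=0$
for all $\gamma\in\Gamma$, so $Y=0$. Thus $\rho'$ factors through the matrix
algebra $\rho_x(B[1/t][\Gamma])$. All derivations of this algebra are inner, so
$c|_\Gamma$ is a coboundary. After subtracting it, $c$ takes values in the
$\Gamma$-invariants, which are the scalars. This proves the claim.

Write $g_i=(g_{i,N})_N$. Consider the compositum of $\Omega_N$, $L(\rhobar)$ and
the finitely many extensions of $L$ of degree at most $N$ which are unramified
outside $S\cup Q_N$. Form $Q'$ by adjoining to $Q$ places whose Frobenius in this
field is $g_{i,N}$. For fixed $n$ and most $N$, every cocycle $G_N\to\ad_n(1)$
factors through this field. A cocycle whose class is trivial at the $i$th new
place has $c(g_i)\in(g_i-1)\ad_n$, and so is killed by $e_{g_i}$. Hence the
classes in $\mathcal{S}_n$ are represented in $\cZ^0$. Finally, the kernel of
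$H^1(\GG,W_n)\to H^1(\GG,\varinjlim W_n)$ has bounded length, so the claim gives
the required bound.
\end{proof}

\subsection{Irreducibility and support}

\begin{thm}\label{thm:irred}
There is a Taylor--Wiles system $Q$ with the following properties.
\begin{enumerate}
\item The irreducible components of $\Spec R_{Q,C}$ have dimension $d_Q$, and are
permuted transitively by $T[2](\cO)$.
\item Every generic point of $\Spec A_C/\varpi$ is in the image of
$\Spec R_{Q,C}$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $Q_1$ as in Proposition \ref{prop:small}. Choose $Q\supset Q_1$ for which
the closed set $Z_Q\cap\Spec R_{Q_1}$ is minimal. By Lemma \ref{lem:tangent} this
set has no large point of dimension one. As the small locus is closed, it has no
large point at all. Put $d=d_Q+|Q|=\dim A_C+g_Q$. The ring $R_{Q_1}$ is the
quotient of $\Rt_Q$ by $d-d_{Q_1}$ elements, so the part of $Z_Q$ lying over
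$\Spec A_C$ has dimension at most $d-5$.

Let $A'$ be the normalisation of $A_C$; it is a complete local domain, finite
over $A_C$. Put $R'=R_Q\otimes_AA'$ and $\Rt'=\Rt_Q\otimes_AA'$, and let
$Z'\subset\Spec\Rt'$ be the preimage of $Z_Q$. Then $\dim Z'\le d-5$.

By the first part of Lemma \ref{lem:relations}, every irreducible component of
$\Spec R'$ has dimension at least $d_Q-3$. By Proposition \ref{prop:small} it
contains a large point of dimension one, and so by the second part of the lemma
it has dimension at least $d_Q$. By (P1), every irreducible component of
$\Spec\Rt'$ has dimension at least $d$.

We now use Grothendieck's connectedness theorem \cite[\S19.2]{BS}: the spectrum of
the quotient of a complete local domain of dimension $n$ by $s$ elements stays
connected on removing a closed set of dimension less than $n-s-1$. By Lemma
\ref{lem:relations} this applies to $R'\widehat\otimes\cO(T)$ with $n-s=d-3$.
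Using the finite surjection in (P1), we deduce that $\Spec\Rt'\setminus Z'$ is
connected.

Next we show that $\Rt'$ is normal, and flat over $A'$, at each $z\notin Z'$.
Write $\Rt'=A'[[y_1,\dots,y_m]]/J$ with $m\ge g_Q$. Choose
$f_1,\dots,f_{m-g_Q}\in J$ whose Jacobian matrix has full rank at $z$. As $A'$ is
excellent, $A'\to A'[[y]]$ is flat with regular fibres. The derivations
$\partial/\partial y_i$ act on these fibres, so the $f_i$ are part of a regular
system of parameters of the fibre at $z$, and likewise at the generisations of
$z$ where they vanish. Hence $(A'[[y]]/(f))_z$ is flat over $A'$ with regular
fibres, and so is a normal domain. Its minimal prime defines a closed set of
dimension $\dim A'+g_Q=d$. Since the components of $\Spec\Rt'$ have dimension at
least $d$, its quotient $\Rt'_z$ must be the whole ring.

So $\Spec\Rt'\setminus Z'$ is normal, connected and dense. Therefore $\Spec\Rt'$
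and $\Spec(\Rt_Q\otimes_AA_C)$ are irreducible of dimension $d$, with generic
point of characteristic zero. Over that point $T[2]$ is the constant group
$T[2](\cO)$, so (1) follows from (P1).

For (2), let $y$ be a height one prime of $A'$ over the given point. By Lemma
\ref{lem:relations} and (P1), $\Spec\Rt'/y$ has dimension at least $d-4$. It
therefore has a point outside $Z'$. There $\Rt'$ is flat over $A'$, so going down
gives a point over $y$ itself. By (P1) there is then such a point in $\Spec R'$.
\end{proof}

\begin{thm}\label{thm:support}
Suppose that an automorphic lift $\pi$ on $C$ contributes to $S(U,V)$, for a
smooth lattice $V$. Take $Q$ as in Theorem \ref{thm:irred}.
\begin{enumerate}
\item $R_C$ is finite over $\cO$, and all its $\Zpbar$-points are automorphic.
\item For each $v|p$ at which $D$ splits, let $y_v$ be a branch lying on $C_v$.
Then there are a Jordan--H\"older factor $\sigma$ of $V/\varpi$ and a point of
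$\Supp M_Q(\sigma)$ lying over all the $y_v$. The representation $\rhobar$ is
modular of weight $\sigma$ and level $U$, and the label of $y_v$ is $\sigma_v$ or
$\sigma_v^\flat$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:supp}, an irreducible component of $\Supp M_Q(V)$ through the
point defined by $\pi$ is an irreducible component of $\Spec R_{Q,C}$. The support
is stable under $T[2](\cO)$, so it contains all of $\Spec R_{Q,C}$. Reducing
modulo $\mathfrak{a}$ gives (1).

By Lemma \ref{lem:branch}, $y_v$ is a generic point of the special fibre of
$C_v$. So some generic point of $\Spec A_C/\varpi$ lies over all the $y_v$. By
Theorem \ref{thm:irred}(2) it lifts to $\Supp M_Q(V/\varpi)$, and by exactness
this lift lies in some $\Supp M_Q(\sigma)$. Then $S(U,\sigma)\ne0$ by Nakayama's
lemma. Proposition \ref{prop:crys}, applied at the levels $Q_N$, shows that
$y_v\in\Spec R^{\lambda_v}$ for any lift $\lambda_v$ of $\sigma_v$. Now apply
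Lemma \ref{lem:branch} and Proposition \ref{prop:crysfibre}.
\end{proof}

\section{Modular lifts on prescribed components}\label{sec:lifts}

\subsection{Base change}
Call $L'/L$ \emph{allowable} if it is totally real, is a tower of cyclic
extensions, and is linearly disjoint from $L(\rhobar)$. There are allowable
extensions with arbitrarily large completions at any finite set of finite places
\cite[Lemma 4.1.2]{CHT}. Base change along them preserves automorphic lifts,
shapes and condition $(*)$. The following is the method of Khare and Wintenberger
\cite{KW}, with Theorem \ref{thm:irred} supplying the lower bound on the
dimension.

\begin{prop}\label{prop:bc}
Let $C$ be a component satisfying $(*)$. Suppose that over an allowable extension
$L'$ there is a modular component $C'$ such that $C'_w$ has the shape of $C_v$
whenever $w|v$. Then $C$ is modular.
\end{prop}
\begin{proof}
By (L3), after enlarging $L'$ we can assume that restriction carries each $C_v$
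into $C'_w$. An automorphic lift on $C'$ has Steinberg places, so it transfers to
some definite quaternion algebra. Thus Theorem \ref{thm:support}(1) applies to
$C'$. At a prime of $R_C/\varpi$ the universal deformation then has finite image
on $G_{L'}$, and so has constant traces. Hence $R_C$ is finite over $\cO$.

Take $Q$ as in Theorem \ref{thm:irred} for $C$. By (P3), $R_{Q,C}$ is finite over
the domain $\Lambda_Q$. They have the same dimension, so there is a prime of
$R_{Q,C}$ over $\mathfrak{a}$. This gives a $\Zpbar$-point of $R_C$. It is
automorphic over $L'$, and hence over $L$ by solvable descent
\cite[Lemma 1.3]{BLGHT}.
\end{proof}

\subsection{Changing the shape at $p$}
We first note that for any finite field $k$ there is a cuspidal representation
$\Theta$ of $\PGL_2(k)$ whose reduction contains $\one$. Indeed, the character of
the projective cover of $\one$ contains the trivial character, and it vanishes at
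a non-trivial unipotent element. The only irreducible characters which are
negative there are the cuspidal ones. So one of them occurs, and Brauer
reciprocity applies. As $\dim\Theta=|k|-1$, its reduction contains no Steinberg
weight. An irreducible representation of $\GL_2(K)$ contains $\Theta$ exactly when
it is supercuspidal of a certain inertial type, whose determinant is trivial.

\begin{thm}\label{thm:lifts}
Let $C$ be a modular component which satisfies $(*)$ and is plain at every $v|p$.
Then every component which has the same shapes as $C$ away from $p$ is modular.
\end{thm}
\begin{proof}
Let $\pi$ lie on $C$. By Proposition \ref{prop:bc}, we may make an allowable base
change, and it then suffices to find one modular component for each choice of
shapes at $p$. We arrange that $\rhobar_v$ and $\ebar$ are trivial on $G_{L_v}$
for $v|p$, that each $\pi_v$ is unramified or an unramified twist of the Steinberg
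representation, and that $[L:\Q]$ and the number of special places are even. Then
$C_v=C^\no$ for $v|p$.

Let $D$ be the definite algebra whose finite ramified places are the special
places of $C$. Take $U$ maximal, except that it is made neat at one auxiliary
place $v$ with $q_v\equiv1\bmod p$ and regular Frobenius. There is no special
component at that place. So every lift contributing to any $S(U,V)$ has the same
shapes as $C$ away from $p$. For $v|p$ choose $\Theta_v$ as above, with inertial
type $\tau_v$. We use the same symbols for representations and for lattices in
them.

\emph{Step 1: we have $\cX_\one\subset\cX^{0,\tau_v}$ for each $v|p$.} Choose a
branch $y_v$ on $C^\no$ for each $v|p$. Its label is $\one$, by Proposition
\ref{prop:crysfibre}. Theorem \ref{thm:support}, with $V$ trivial, gives a point
of $\Supp M_Q(\one)$ over the $y_v$. By exactness it lies in
$\Supp M_Q(\otimes_v\Theta_v)$. By Lemma \ref{lem:supp}, $y_v$ lies on a component
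of type $\tau_v$, and Lemma \ref{lem:branch} gives the claim.

\emph{Step 2: choosing new branches.} Partition the places above $p$ into sets
$P^{\mathrm{sp}}$, $P^\ord$ and $P^{\mathrm{pl}}$ according to the desired shapes.
For each $v|p$ we choose a branch $y_v$ and a non-special component $C'_v$
through it.

If $v\notin P^{\mathrm{sp}}$, take $y_v$ on $C^\ord$ but not on $C^\no$, using Lemma
\ref{lem:ordnotno}. Its label is $\one$. By Step 1 and Lemma \ref{lem:branch} we
can take $C'_v$ of type $\tau_v$, so that it is plain.

If $v\in P^{\mathrm{sp}}$, take $y_v$ with label $\St$. This is possible because
$\cX_\St$ is closed and stable under unramified twists, so that by (S1) it
contains the trivial representation. Take for $C'_v$ a component given by Lemmas
\ref{lem:cover} and \ref{lem:branch}.

Put $C'_v=C_v$ for $v\nmid p$. If $P^{\mathrm{sp}}$ is empty, then $C'$ has the
same shapes as $C$, so it is modular by Proposition \ref{prop:bc}. We carry out
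Step 3 in this case first. That case and Proposition \ref{prop:bc} then show that
$C'$ is modular for any $P^{\mathrm{sp}}$, and we carry out Step 3 again.

\emph{Step 3: changing the type.} A lift on $C'$ contributes to $S(U,V)$ for some
smooth lattice $V=\otimes V_v$ with $V_v=\Theta_v$ for $v\notin P^{\mathrm{sp}}$.
Apply Theorem \ref{thm:support}(2) to $C'$, obtaining a weight $\sigma$ and a point
$x\in\Supp M_Q(\sigma)$ over the $y_v$. The labels force $\sigma_v=\St$ for
$v\in P^{\mathrm{sp}}$. At the other places they force $\sigma_v\in\{\one,\St\}$,
so $\sigma_v=\one$ because $\St$ does not occur in $\Theta_v$. Hence $\sigma$ also
occurs in the reduction of
\[V'=\bigotimes_{v\in P^{\mathrm{sp}}}\St\otimes\bigotimes_{v\in P^\ord}\one
 \otimes\bigotimes_{v\in P^{\mathrm{pl}}}\Theta_v,\]
where $\St$ and $\one$ are now taken in characteristic zero. So
$x\in\Supp M_Q(V')$. By Lemma \ref{lem:supp} there is a lift $\pi''$ contributing
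to $S(U,V')$ whose component $C''$ satisfies $y_v\in C''_v$ for all $v|p$.

For $v\in P^{\mathrm{pl}}$, the representation $\pi''_v$ is supercuspidal, so
$C''_v$ is plain. For $v\in P^\ord$ it is unramified, so $C''_v$ is $C^\ord$ or
$C^\no$, and the choice of $y_v$ excludes $C^\no$. For $v\in P^{\mathrm{sp}}$, the
component $C''_v$ has trivial type. If it were not special, we would have
$\cX_\St\subset\cX^0$ by Lemma \ref{lem:branch}, contrary to Proposition
\ref{prop:crysfibre}. So $C''$ has the desired shapes.
\end{proof}

\section{Global consequences}\label{sec:global}

\subsection{Quaternion algebras}

\begin{thm}\label{thm:quat}
Let $D$ be a totally definite quaternion algebra over a totally real field $L$,
and let $\rhobar:G_L\to\GL_2(\Fpbar)$ be irreducible and modular for $D$, of level
$U$. Then $\rhobar$ is modular of weight $\sigma$ if and only if
$\sigma\in W^?(\rhobar)$.

Given a finite extension $L_1/L$, the level in weight $\sigma$ can be taken
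maximal at every $v\nmid p$ such that $D_v$ is split, $U_v$ is maximal, and $v$
does not split completely in $L_1$.
\end{thm}
\begin{proof}
Any level can be made neat by shrinking it at a place which splits completely in
$L_1$. Suppose that $\rhobar$ is modular of weight $\sigma$. Where $D$ splits,
$\sigma_v$ is predicted by Proposition \ref{prop:crys} and Theorem \ref{thm:GLS}.
For the other places, take a smooth lattice $V$ whose reduction contains $\sigma$
and with $V_v=[\sigma_v]$ wherever $D$ ramifies. Some lift contributes to it, and
local-global compatibility shows that these $\sigma_v$ are predicted.

Conversely, let $\sigma\in W^?(\rhobar)$. We define a component $C$. Away from $p$
it agrees with the component of the lift in Lemma \ref{lem:raise}.

If $v|p$ and $D_v$ is split, then by Theorem \ref{thm:GLS} and Proposition
\ref{prop:crysfibre} there is a branch $y_v$ with label $\sigma_v$ or
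$\sigma_v^\flat$. Let $C_v$ be a non-special component through it. If
$\sigma_v=\chibar\circ\det$ is a character, then $\cX_{\sigma_v}$ is a twist of
$\cX_\one$, and we take $C_v$ of type $[\chibar]\oplus[\chibar]$.

If $v|p$ and $D_v$ is ramified, take $C_v$ of type
$[\sigma_v]\oplus[\sigma_v]^{q_v}$, and special if this type is scalar. Such a
component exists because $\sigma_v$ is predicted. In the scalar case one lifts
the extension class to a Kummer class of non-zero valuation; in the other case an
unramified twist gives the lift determinant $\mu$.

By Theorem \ref{thm:lifts} there is an automorphic lift $\pi$ on $C$. It is in the
discrete series wherever $D$ ramifies, since this is determined by the inertial
type and the shape. So it contributes to some $S(U',V)$, with $U'$ as in the
statement and with $V_v=[\sigma_v]$ whenever $\sigma_v$ is a character. Theorem
\ref{thm:support}(2) gives a weight $\sigma'$ in which $\rhobar$ is modular of
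level $U'$. If $\sigma_v$ is a character, then $\sigma'_v=\sigma_v$ by the choice
of $V_v$. Otherwise the label of $y_v$ shows that
$\sigma'^\flat_v=\sigma_v^\flat$. Thus $\sigma'_v=\sigma_v$, except possibly when
$\sigma_v$ is Steinberg and $\sigma'_v=\sigma_v^\flat$. Lemma \ref{lem:entail},
applied at each such place in turn, completes the proof.
\end{proof}

\subsection{Unitary groups}

\begin{thm}\label{thm:unitary}
Let $G/F^+$ be the unitary group of a totally definite Hermitian plane over an
imaginary CM field $F$, and let $\rbar:G_F\to\GL_2(\Fpbar)$ be irreducible and
modular for $G$. Then $\rbar$ has a descent, and $\rbar$ is modular of weight
$\sigma$ if and only if $\sigma\in W^?(\rbar)$.

If $\rbar$ is modular of a level which is hyperspecial at some set of inert
places not dividing $p$, then the level in weight $\sigma$ can be taken
hyperspecial at those places.
\end{thm}
\begin{proof}
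We use the notation of Section \ref{ss:unitary}, write $\A_f=\A_{L,f}$, and let
$\eta$ be the quadratic character of $F/L$. Choose the maximal order away from $p$
so that the given hyperspecial subgroups are the $\bK_v^G$. Since
$\nu(\Gt(L))$ is the group of totally positive elements,
\[\Gt^0:=\Gt(L)\,\A_{F,f}^\times\,G(\A_f)=\ker(\eta\circ\nu),\]
which is open of index two in $\Gt(\A_f)$. An irreducible representation of
$\widetilde\bK_p$ stays irreducible on $\bK_p^G$: at a place where $D$ splits it
is already irreducible on $\SL_2(\cO_{L_v})$, and elsewhere it is a character. By
Frobenius reciprocity, every Serre weight for $G$ is such a restriction.

Let $f$ be an eigenform for $\rbar$ of weight $\sigma$. We may assume that it has
a central character $\omega$, a character of the norm one finite ideles of $F$.
Let $\mathcal{U}_0\subset\A_{F,f}^\times$ be compact open, maximal at the
hyperspecial places, with $\omega$ trivial on its norm one elements. By
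Chevalley's theorem we can shrink it at split places to a subgroup $\mathcal{U}$
with
\[\cO_L^\times\cap\Nm\mathcal{U}\subset\Nm(\cO_F^\times\cap\mathcal{U}_0).\]
Then $\omega$ is trivial on the norm one elements of $F^\times\mathcal{U}$. So it
extends to a character $\chi$ of $\A_{F,f}^\times/F^\times\mathcal{U}$.

Define $\tilde f(\gamma zg)=\chi(z)f(g)$ on $\Gt^0$, and extend it by zero. This is
well defined. Indeed, if $\gamma z\in G(\A_f)$, then $\nu(\gamma)$ is a local norm
everywhere, so $\gamma\in F^\times G(L)$ by the Hasse norm theorem. The extension
commutes with $G(\A_f)$, and $\tilde f$ is invariant under
$\widetilde\bK_v=\cO_{F,v}^\times\bK_v^G$ at the hyperspecial places.

Take the span of the coordinates of $\tilde f$ under $\widetilde\bK_p$ and the
Hecke operators at all good places. It is finite-dimensional, it is a sum of
copies of $\sigma^\vee$ under $\bK^G_p$, and the $T_w,S_w$ act on it as on $f$. An
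irreducible submodule, restricted to $D_f^\times$, is an eigenform of some weight
$\sigma_0$ with $(\sigma_0\otimes\chi^{-1})|_{\bK_p^G}\cong\sigma$. Let $\rhobar$ be
its semisimple Galois representation. Its central character shows that
$\chi|_{\A_L^\times}=\ebar(\det\rhobar)^{-1}$. At a good split place $v=ww^c$ we
have
\[T_w=\chi(\varpi_{w^c})^{-1}T_v,\qquad S_w=\chi(\varpi_{w^c})^{-2}S_v.\]
By the Chebotarev theorem, $(\rhobar,\chi)$ is a descent of $\rbar$. Theorem
\ref{thm:quat} gives $\sigma_0\in W^?(\rhobar)$, so $\sigma\in W^?(\rbar)$.

Conversely, keep this descent, and let $\sigma_0'\in W^?(\rhobar)$. Theorem
\ref{thm:quat}, with $L_1=F$, gives an eigenform $f'$ for $\rhobar$ of weight
$\sigma'_0$, whose level is maximal at the hyperspecial inert places. The function
$(g,z)\mapsto\chi(z)f'(g)$ is a form on $\Gt$. By the formulas above, its
restriction to $G(\A_f)$ is an eigenform for $\rbar$ of weight
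$(\sigma'_0\otimes\chi^{-1})|_{\bK^G_p}$, provided that it is non-zero.

If the restriction vanished, the form would vanish on $\Gt^0$. For a good inert
place $v$, the form $T_vf'$ would then be supported in $\Gt^0$, and being a
multiple of $f'$ it would be zero. So $\tr\rhobar$ would vanish on
$G_L\setminus G_F$. This is impossible, because $\rbar$ is irreducible and so
$\rhobar(G_F)$ spans $M_2(\Fpbar)$.
\end{proof}

\end{document}
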